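\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\eps{\varepsilon}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathsf E}}
\def\T{{\mathsf T}}
\def\Pc{{\mathcal P}}

\title{On the additive energy and sumsets of convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
Annotation.
\end{center}

{\it\small
We prove by an elementary argument that every convex set of $n$ real numbers has additive energy $O(n^{12/5})$. The proof counts additive quadruples whose indices satisfy a prescribed linear relation. Combining this count with higher energies, we lower the exponent to $79/33+\eps$ and show that any two convex sets of size $n$ have at least $n^{18/11-o(1)}$ distinct sums.
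}

\section{Introduction}
\label{sec:introduction}

A set $A=\{a_1<\dots<a_n\}\subset\R$ is {\it convex} if its gaps $a_i-a_{i-1}$ increase strictly. A conjecture going back to Erd\H{o}s and Hegyv\'ari \cite{Heg} predicts that $|A\pm A|\ge n^{2-o(1)}$ for such sets. Its stronger form says that the {\it additive energy} $\E(A)$, which counts the solutions of $a+b=c+d$ in $A$, is at most $n^{2+o(1)}$.

The basic estimates are $|A\pm A|\gg n^{3/2}$, due to Elekes, Nathanson and Ruzsa \cite{ENR}, and $\E(A)\ll n^{5/2}$, due to Konyagin and to Garaev (see \cite{Garaev,IKRT}). Shkredov passed the exponent $5/2$ with his operator method, and in \cite{Sh} he reached $32/13=2.4615\ldots$, up to logarithms. The best exponent we know of in the literature is $123/50+\eps=2.46+\eps$, obtained by Bloom \cite{Bloom}. Under additional hypotheses on the higher differences of the sequence, Olmezov \cite{Ol1} found exponents as small as $7/3$. We assume convexity only.

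\begin{theorem}
\label{t:main}
Every finite convex set $A\subset\R$ satisfies
$$
    \E(A)\ll |A|^{12/5}\,.
$$
\end{theorem}

The proof is short and uses neither incidence theorems nor eigenvalues. It also bounds the number of popular sums and differences, see Theorem \ref{t:tail}. This extra information can be fed into the method of higher energies, and the exponent then drops further.

\begin{theorem}
\label{t:energy}
For every finite convex set $A\subset\R$ and every $\eps>0$,
$$
    \E(A)\ll_\eps |A|^{79/33+\eps}\,.
$$
\end{theorem}

Here $79/33=2.3939\ldots$

Let us turn to sumsets. For $|A+A|$ the exponent $3/2$ was raised to $14/9$ by Schoen and Shkredov \cite{SS}, and later to $30/19$ by Rudnev and Stevens \cite{RS} and to $46/29$ by Cushman \cite{Cushman}. Recently Cushman, Demeter and Wu \cite{CDW} proved an essentially sharp bound for the three--fold energy of points on a convex curve. They deduced that $|A+A|\ge n^{8/5-o(1)}$ and $|A-A|\ge n^{5/3-o(1)}$. We obtain the exponent $18/11=1.6363\ldots$ for sums, and the two summands may be different.

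\begin{theorem}
\label{t:sumset}
Let $A,B\subset\R$ be convex sets with $|A|=|B|=n$. Then for every $\eps>0$,
$$
    |A+B|,\ |A-B|\gg_\eps n^{18/11-\eps}\,.
$$
\end{theorem}

The conjectures themselves remain open, and for $A-A$ the bound of \cite{CDW} is stronger than Theorem \ref{t:sumset}.

In \cite{Sh,Bloom} convexity enters only through bounds of Szemer\'edi--Trotter type for the convolution of $A$ with an arbitrary set. We use the convexity of all four variables in the equation $a_i+a_l=a_j+a_k$ at once. Call $j+k-i-l$ the {\it defect} of a solution. In section \ref{sec:parallelograms} we show that the solutions with a given defect have a monotonicity property which forces their number to be $O(n^{5/3})$. Summed over all defects, this gives only $n^{8/3}$. Suppose, however, that a typical difference has $K$ representations. Passing twice to neighbouring representations, once for each pair of opposite sides of the quadruple, we find about $n^2/K$ solutions with sides of index length $O(n/K)$ and with defect $O(n/K^2)$. For such solutions the bound per defect is $n(n/K)^{2/3}$. Thus
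$$
    \frac{n^2}{K}\ll \frac{n}{K^2}\cdot n\Big(\frac nK\Big)^{2/3},
$$
which means $K\ll n^{2/5}$. Section \ref{sec:energy} turns this sketch into a proof. Section \ref{sec:triples} contains a local inequality for higher energies, and Theorems \ref{t:energy} and \ref{t:sumset} are derived from it in section \ref{sec:applications}.

Several ingredients are borrowed. Counting neighbouring representations is Garaev's idea \cite{Garaev}. It was developed under the name of lucky pairs in \cite{BHR}, it appears for triples in \cite{CDW}, and it is close to Jarn\'{\i}k's argument \cite{Jarnik} for lattice points on convex curves. The Cauchy--Schwarz argument of section \ref{sec:triples} is a localized form of the one in \cite{SS,Sh}, see also \cite{Ol2,RS}. It was combined with three--fold energies in \cite{MRSS,CDW}. The new ingredients are Proposition \ref{p:defect} and the bound for short differences which follows from it, Corollary \ref{c:short}.

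\section{Definitions}
\label{sec:definitions}

All sets are finite, and a set is identified with its indicator function. For finitely supported functions on $\R$ put
$$
    (f*g)(x)=\sum_y f(y)g(x-y)\,,\qquad (f\circ g)(x)=\sum_y f(y)g(y+x)\,.
$$
Norms are taken with respect to counting measure. We write
$$
    \E(A,B)=\|A*B\|_2^2\,,\qquad \E_q(A)=\sum_x (A\circ A)(x)^q\,,\qquad \T_3(A)=\|A*A*A\|_2^2\,,
$$
so that $\E(A)=\E(A,A)=\E_2(A)$. Also $[n]=\{1,\dots,n\}$.

Let $A=\{a_1<\dots<a_n\}$ and let $H\in[n]$. The set of {\it short pairs} of $A$ is
$$
    \Pc_H=\{(a_i,a_j)~:~0<|i-j|\le H\}\,.
$$
For $Y\subseteq A$ put
$$
    \rho^Y_H(t)=|\{(y,z)\in\Pc_H\cap Y^2~:~y-z=t\}|\,,\qquad \rho_H=\rho_H^A\,.
$$
Indices always refer to $A$ and not to $Y$. These functions are even, $\rho_H^Y\le\rho_H$, and $\sum_t\rho_H(t)\le 2nH$.

Given $H$, we always write $L=\lceil n/H\rceil\le 2n/H$. For $\nu\in[L]$ the $\nu$th {\it block} is $\{i\in[n]:\lceil i/H\rceil=\nu\}$. The $\nu$th {\it window} is the union of this block and the next one, if there is a next one. The indices of a short pair lie in a common window. For $I\subseteq[n]$ put $A_I=\{a_i:i\in I\}$.

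If $A$ is convex then
\begin{equation}\label{f:convex}
    a_{i+h}-a_i \ \mbox{ is strictly increasing in } i \mbox{ for each fixed } h\ge1\,.
\end{equation}
A convex set is {\it balanced} if all its gaps lie in $[\alpha,2\alpha]$ for some $\alpha>0$.

\begin{definition}
A parallelogram of a convex set $A$ is a quadruple $(i,j,k,l)\in[n]^4$ such that
$$
    i<j\,,\qquad i<k\,,\qquad a_i+a_l=a_j+a_k\,.
$$
Its defect is $s=(j-i)-(l-k)=(k-i)-(l-j)$.
\end{definition}

The definition is symmetric in $j$ and $k$, and $j=k$ is allowed. Necessarily $j,k<l$. The defect is positive, because $l-k\ge j-i$ and (\ref{f:convex}) would give $a_l-a_k>a_j-a_i$.

The constants in $\ll$, $\gg$ and $O(\cdot)$ are absolute unless a subscript says otherwise. We write $X\lesssim Y$ if $X\ll_\eps n^\eps Y$ for every $\eps>0$. Logarithms have base $2$, and $n\ge2$ throughout.

\section{Preliminaries}
\label{sec:preliminaries}

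The first lemma moves energy from popular sums or differences to short pairs. It needs no convexity, and it is the only statement of this section used for Theorem \ref{t:main}.

\begin{lemma}
\label{l:local}
Let $Y\subseteq A\subset\R$, $|A|=n$ and $H\in[n]$. Let $r$ be either $Y\circ Y$ or $Y*Y$. Then
$$
    \sum_{x\,:\,r(x)\ge4L}r(x)^2\le 4L\sum_t\rho_H^Y(t)^2\,.
$$
\end{lemma}

\begin{proof}
List the representations $x=a_j\mp a_i$ with $a_i,a_j\in Y$ by increasing $i$. Along the list $j$ is monotone, so the pair of blocks containing $i$ and $j$ takes at most $2L$ values. If $r(x)\ge4L$, then by Cauchy--Schwarz at least
$$
    \frac{r(x)^2}{2L}-r(x)\ge\frac{r(x)^2}{4L}
$$
ordered pairs of distinct representations $(i,j)$, $(i',j')$ have the same pair of blocks. For these, $(a_i,a_{i'})$ and $(a_j,a_{j'})$ are short pairs and $a_j-a_{j'}=\pm(a_i-a_{i'})$. This equation has $\sum_t\rho_H^Y(t)^2$ solutions in short pairs from $Y$, and each solution determines $x$.
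\end{proof}

The next estimate is proved by Garaev's argument. For $I=[n]$ it is well known.

\begin{lemma}
\label{l:third}
Let $A$ be convex, $|A|=n$, let $I\subseteq[n]$ be an interval, and put $r_I(t)=|\{i\in I: a_i+t\in A\}|$. Then
$$
    \sum_{t>0\,:\,r_I(t)\ge2}r_I(t)^3\ll|I|^3\log n\,.
$$
In particular, $\E_3(A)\ll n^3\log n$.
\end{lemma}

\begin{proof}
Let $t>0$ and $r_I(t)\ge\tau\ge2$. Among the indices counted by $r_I(t)$, at least $\tau/4$ neighbouring pairs $i<k$ satisfy $k-i\le4|I|/\tau$. Writing $a_j=a_i+t$ and $a_l=a_k+t$ we get a parallelogram, so $1\le l-j<k-i$. Since $a_l-a_j=a_k-a_i$, property (\ref{f:convex}) shows that $(i,k-i,l-j)$ determines $j$, and hence $t$. There are at most $|I|(4|I|/\tau)^2$ such triples. So the number of $t>0$ with $r_I(t)\ge\tau$ is $O(|I|^3\tau^{-3})$, and we sum over dyadic $\tau$.
\end{proof}

We use two standard consequences of H\"older's inequality for Fourier transforms, taken on the group generated by the sets involved:
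\begin{equation}\label{f:holder4}
    |\{(x_1,\dots,x_4)\in X_1\times\dots\times X_4~:~x_1+x_4=x_2+x_3\}|\le\prod_{q=1}^4\E(X_q)^{1/4}\,,
\end{equation}
\begin{equation}\label{f:holder6}
    \|X_1*X_2*X_3\|_2^2\le\prod_{q=1}^3\T_3(X_q)^{1/3}\,.
\end{equation}

The only other result which we quote is the theorem of Cushman, Demeter and Wu \cite[Theorem 1.1]{CDW}.

\begin{theorem}
\label{t:CDW}
For every $\eps>0$ there is $C_\eps$ with the following property. If $f:\R\to\R$ is strictly convex and $X\subset\R$ is finite, then the system
$$
    x_1+x_2+x_3=x_4+x_5+x_6\,,\qquad f(x_1)+f(x_2)+f(x_3)=f(x_4)+f(x_5)+f(x_6)
$$
has at most $C_\eps|X|^{3+\eps}$ solutions in $X^6$.
\end{theorem}

\begin{corollary}
\label{c:narrow}
Let $B=\{b_1<\dots<b_m\}$ be a convex set whose gaps lie in $[g,(1+\theta)g]$, where $g>0$, $\theta\ge0$. Then
$$
    \T_3(B)\ll_\eps(1+\theta m)\,m^{3+\eps}\,.
$$
\end{corollary}

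\begin{proof}
For small $\eta>0$ the sequence $b_i-\eta i^2$ still has increasing differences. Extend it piecewise linearly to a convex function on $\R$ and add $\eta x^2$. This gives a strictly convex $f$ with $f(i)=b_i$.

We have $|b_i-b_j-g(i-j)|\le\theta gm$ for all $i,j$. So for any solution of $b_{i_1}+b_{i_2}+b_{i_3}=b_{i_4}+b_{i_5}+b_{i_6}$ the integer $s=i_1+i_2+i_3-i_4-i_5-i_6$ satisfies $|s|\le3\theta m$. By Cauchy--Schwarz no value of $s$ has more solutions than $s=0$, and Theorem \ref{t:CDW} bounds the number of those.
\end{proof}

\section{Parallelograms}
\label{sec:parallelograms}

In this section $A=\{a_1<\dots<a_n\}$ is an arbitrary convex set. We begin by showing that, once the defect and one inner vertex of a parallelogram are fixed, its two outer vertices can only move in the same direction.

\begin{lemma}
\label{l:monotone}
Let $(i,j,k,l)$ and $(i',j',k',l')$ be distinct parallelograms with the same defect. If $j=j'$ or $k=k'$, then
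$$
    (i'-i)(l'-l)>0\,.
$$
\end{lemma}

\begin{proof}
By symmetry let $j=j'$. Put $u=i'-i$, $v=l'-l$ and $w=k'-k$. Equality of the defects means that $w=u+v$, and subtracting the two equations gives
\begin{equation}\label{f:step}
    (a_{i+u}-a_i)+(a_{l+v}-a_l)=a_{k+w}-a_k\,.
\end{equation}
Interchanging the parallelograms if necessary, we may assume $w\ge0$. Suppose that $uv\le0$. Since $u,v$ are not both zero, either $v>0\ge u$ or $u>0\ge v$.

In the first case $v=w+|u|$, and (\ref{f:step}) can be written as
$$
    (a_{l+w}-a_l)+(a_{l'}-a_{l'-|u|})=(a_{k+w}-a_k)+(a_i-a_{i-|u|})\,.
$$
Here $l>k$ and $l'>l>i$. By (\ref{f:convex}) each bracket on the left is at least the corresponding bracket on the right. One of the two inequalities is strict, as $w+|u|>0$. This is a contradiction.

In the second case $u=w+|v|$, and (\ref{f:step}) becomes
$$
    (a_{i+w}-a_i)+(a_{i'}-a_{i'-|v|})=(a_{k+w}-a_k)+(a_l-a_{l-|v|})\,.
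$$
Now $i<k$ and $i'<l'\le l$, so in the same way the left side is strictly smaller than the right side. This is again impossible.
\end{proof}

The proof of our main counting statement applies the lemma twice, once at each inner vertex.

\begin{proposition}
\label{p:defect}
Let $s$ be a positive integer and let $H_1,H_2\ge1$ be real. The number of parallelograms of defect $s$ with $j-i\le H_1$ and $k-i\le H_2$ is at most
$$
    4n(H_1H_2)^{1/3}\,.
$$
\end{proposition}

\begin{proof}
Put $M=(H_1H_2)^{1/3}\ge1$. For each $j$, list the parallelograms in question with this second coordinate by increasing $i$. By Lemma \ref{l:monotone}, the successor of $(i,j,k,l)$ in its list has the form
$$
    (i+u,\ j,\ k+u+v,\ l+v)\,,\qquad u,v\ge1\,.
$$
Within one list $j-H_1\le i<j$, and $j<l\le j+H_2$ because $l-j=k-i-s$. So the steps $u$ of the list sum to at most $H_1$, and the steps $v$ sum to at most $H_2$. Discard the last member of each list, and also each member whose step has $u>H_1/M$ or $v>H_2/M$. In total we discard at most $n(1+2M)$ parallelograms.

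We claim that a remaining parallelogram is determined by the triple $(k,u,v)$. By (\ref{f:step}) it satisfies
$$
    (a_{i+u}-a_i)+(a_{l+v}-a_l)=a_{k+u+v}-a_k\,,
$$
and the right side depends on the triple only. Suppose that two distinct parallelograms had the same triple. They share $k$ and the defect, so by Lemma \ref{l:monotone} one of them has both the larger $i$ and the larger $l$. By (\ref{f:convex}) its left side is strictly larger, which is absurd.

There are at most $n\cdot(H_1/M)(H_2/M)=nM$ triples. Hence the total is at most $n(1+3M)\le4nM$.
\end{proof}

Neighbouring representations of a short popular difference form parallelograms of small defect. This leads to the following estimate.

\begin{corollary}
\label{c:short}
For all $H\in[n]$ and $\tau>0$,
\begin{equation}\label{f:short_tail}
    \sum_{t\,:\,\rho_H(t)\ge\tau}\rho_H(t)^2\ll(nH)^{4/3}\tau^{-1/3}\,.
\end{equation}
Consequently,
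\begin{equation}\label{f:short_energy}
    \sum_t\rho_H(t)^2\ll(nH)^{5/4}\,.
\end{equation}
\end{corollary}

\begin{proof}
Since $\rho_H\le n$, we may assume $\tau\le n$. First let $\tau\ge2$ and put $D=\{t>0:\rho_H(t)\ge\tau\}$. For $t\in D$ write its short representations as
$$
    t=a_{j_1}-a_{i_1}=\dots=a_{j_m}-a_{i_m}\,,\qquad i_1<\dots<i_m\,,\qquad m\ge\tau\,.
$$
Each quadruple $(i_\nu,j_\nu,i_{\nu+1},j_{\nu+1})$ is a parallelogram, with positive defect
$$
    s_\nu=(j_\nu-i_\nu)-(j_{\nu+1}-i_{\nu+1})\,.
$$
By telescoping, $\sum_\nu s_\nu\le H$ and $\sum_\nu(i_{\nu+1}-i_\nu)\le n$. So at least $(m-1)/2\ge\tau/4$ values of $\nu$ satisfy both
$$
    s_\nu\le\frac{4H}{m-1}\le\frac{8H}{\tau}\qquad\mbox{and}\qquad i_{\nu+1}-i_\nu\le\frac{4n}{m-1}\le\frac{8n}{\tau}\,.
$$
Different pairs $(t,\nu)$ give different parallelograms. Apply Proposition \ref{p:defect} with $H_1=H$ and $H_2=8n/\tau$ to each positive integer $s\le8H/\tau$. We obtain
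$$
    \frac{\tau|D|}4\le\frac{8H}\tau\cdot4n\Big(\frac{8nH}\tau\Big)^{1/3},
$$
that is, $|D|\ll(nH)^{4/3}\tau^{-7/3}$. Dyadic summation gives (\ref{f:short_tail}) for $\tau\ge2$. The case $\tau<2$ follows, because the terms with $\rho_H(t)=1$ contribute at most $2nH$.

The terms with $\rho_H(t)<\tau$ contribute at most $2nH\tau$ to (\ref{f:short_energy}). Taking $\tau=(nH)^{1/4}$ finishes the proof.
\end{proof}

\section{Popular sums and differences of convex sets}
\label{sec:energy}

We can now prove Theorem \ref{t:main} in a stronger form.

\begin{theorem}
\label{t:tail}
Let $A$ be a convex set, $|A|=n$, and let $r$ be either $A\circ A$ or $A*A$. Then for all $\tau\ge1$,
\begin{equation}\label{f:tail}
    \sum_{x\,:\,r(x)\ge\tau}r(x)^2\ll n^{5/2}\tau^{-1/4}\,.
\end{equation}
In particular,
$$
    \E(A)\ll n^{12/5}\qquad\mbox{and}\qquad\E_{9/4}(A)\ll n^{5/2}\log n\,.
$$
\end{theorem}

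\begin{proof}
We have $r\le n$, and the terms with $r(x)<8$ contribute at most $8n^2$. So it is enough to treat $8\le\tau\le n$. Put $H=\lceil8n/\tau\rceil$. Then $H\in[n]$, $H\le9n/\tau$ and $L\le\lceil\tau/8\rceil\le\tau/4$. By Lemma \ref{l:local} and (\ref{f:short_energy}),
$$
    \sum_{x\,:\,r(x)\ge\tau}r(x)^2\le4L\sum_t\rho_H(t)^2\ll\tau\Big(\frac{n^2}\tau\Big)^{5/4}=n^{5/2}\tau^{-1/4}\,.
$$
It follows that $\E(A)\ll\tau n^2+n^{5/2}\tau^{-1/4}$, and we choose $\tau=n^{2/5}$. Finally, by (\ref{f:tail}) each dyadic range of values of $A\circ A$ contributes $O(n^{5/2})$ to $\E_{9/4}(A)$.
\end{proof}

\section{Triples containing a short pair}
\label{sec:triples}

Corollary \ref{c:short} is most effective when $H$ is much smaller than $n$. To combine it with higher energies, we need a version of the usual inequality for triples in which two of the three points form a short pair. This restriction keeps a proportion of about $H/n$ of all triples, and the upper bound should decrease by the same factor. For balanced sets it does.

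\begin{proposition}
\label{p:triples}
Let each of $A,B$ be a balanced convex set or the negative of one, with $|A|=|B|=n$. Let $H$ be an integer, $\sqrt n\le H\le n$. Put $R=A*B$, and let $\Pc_H$ and $\rho_H$ refer to $B$. Then
\begin{equation}\label{f:triples}
    \sum_{x\in A}\ \sum_{(y,z)\in\Pc_H}\big(R(x+y)\,R(x+z)\,\rho_H(y-z)\big)^{1/2}\lesssim n^{5/2}H\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $C(p,p')$ be the number of $x\in A$, $(y,z)\in\Pc_H$ with $x+y=p$ and $x+z=p'$. By Cauchy--Schwarz, the left side of (\ref{f:triples}) is at most $(UV)^{1/2}$, where
$$
    U=\sum_{p,p'}C(p,p')^2\,,\qquad V=\sum_{p,p'}R(p)R(p')\rho_H(p-p')\,.
$$
We show that $U\lesssim n^2H$ and $V\lesssim n^3H$.

Two triples give the same $(p,p')$ exactly when they have the form $(x,y,z)$ and $(x-t,y+t,z+t)$. Hence
$$
    U=\sum_t(A\circ A)(t)\,Q(t)\,,\qquad Q(t)=|\{(y,z)\in\Pc_H~:~(y+t,z+t)\in\Pc_H\}|\,.
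$$
The functions $A\circ A$ and $Q$ are even, and they do not change if $A$ or $B$ is replaced by its negative. So in bounding $U$ we may take both sets to be convex. Let $r_I$ be the function of Lemma \ref{l:third} for the set $B$. For $t>0$, with $I$ running over the $L$ windows, we have
$$
    Q(t)^{3/2}\le\Big(\sum_{I\,:\,r_I(t)\ge2}r_I(t)^2\Big)^{3/2}\le L^{1/2}\sum_{I\,:\,r_I(t)\ge2}r_I(t)^3\,.
$$
Lemma \ref{l:third} gives $\sum_{t>0}Q(t)^{3/2}\lesssim L^{3/2}H^3\ll(nH)^{3/2}$. Also $Q(0)\le2nH$. By H\"older's inequality,
$$
    U\le\E_3(A)^{1/3}\,\|Q\|_{3/2}\lesssim n\cdot nH\,.
$$

The quantity $V$ counts the solutions of $a+b+z=a'+b'+y$ with $a,a'\in A$, $b,b'\in B$ and $(y,z)\in\Pc_H$. Letting $I,J,J'$ run over windows, we get
$$
    V\le\sum_I\|A*B*B_I\|_2^2\le\sum_I\Big\|\sum_{J,J'}A_J*B_{J'}*B_I\Big\|_2^2\,.
$$
For fixed $I$ and $p\in\R$ there are only $O(L)$ pairs $(J,J')$ with $p\in A_J+B_{J'}+B_I$. To see this, let the gaps of $A$ and $B$ lie in $[\alpha,2\alpha]$ and $[\beta,2\beta]$. If $\alpha\ge\beta$, fix $J'$. The set $p-B_{J'}-B_I$ lies in an interval of length $8H\beta\le8H\alpha$. This interval contains at most $8H+1$ elements of $A$, which are consecutive, so there are $O(1)$ choices of $J$. If $\alpha<\beta$, fix $J$ instead. Then $p-A_J-B_I$ lies in an interval of length $8H\beta$, and there are $O(1)$ choices of $J'$. By Cauchy--Schwarz and (\ref{f:holder6}) we conclude that
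\begin{equation}\label{f:V}
    V\ll L\sum_{I,J,J'}\|A_J*B_{J'}*B_I\|_2^2\le L\Big(\sum_J\T_3(A_J)^{1/3}\Big)\Big(\sum_I\T_3(B_I)^{1/3}\Big)^2.
\end{equation}

Let $\alpha\theta_J$ be the difference between the largest and the smallest gap of $A_J$, with $\theta_J=0$ if $|J|=1$. The gaps of $A$ are monotone and lie in $[\alpha,2\alpha]$, and windows whose numbers have the same parity are disjoint. Therefore $\sum_J\theta_J\le2$. Corollary \ref{c:narrow}, applied to $A_J$ or $-A_J$, and H\"older's inequality give
$$
    \sum_J\T_3(A_J)^{1/3}\lesssim H\sum_J(1+\theta_JH)^{1/3}\le HL^{2/3}(L+2H)^{1/3}\ll H^{4/3}L^{2/3}\,.
$$
In the last step we used $L\le2n/H\le2H$. The same bound holds for $B$. Thus (\ref{f:V}) yields $V\lesssim L^3H^4\ll n^3H$, as claimed.
\end{proof}

The next two lemmas show that the restriction to balanced sets costs only logarithms. For a convex set $A$ write $g_i=a_i-a_{i-1}$, $2\le i\le n$, and
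$$
    A^{(\mu)}=\{a_i~:~i\ge2,\ 2^\mu\le g_i<2^{\mu+1}\}\,,\qquad\mu\in\Z\,.
$$
These sets are disjoint. Each consists of consecutive elements of $A$ and is a balanced convex set.

\begin{lemma}
\label{l:balanced_energy}
If $A$ is convex and $|A|=n$, then
$$
    \E(A)\ll n^2+\log^3n\cdot\sum_\mu\E(A^{(\mu)})\,.
$$
\end{lemma}

\begin{proof}
The energy is at most $2n^2$ plus four times the number of parallelograms. Every parallelogram satisfies
$$
    g_l\le a_l-a_k=a_j-a_i\le ng_j\,.
$$
Consider first those with $a_i-a_1<g_l/n$. Given $k$ and $l$, the number $a_j=a_l-a_k+a_i$ lies in a fixed half--open interval of length $g_l/n$. Two admissible values $j<j'$ would give $a_{j'}-a_j\ge g_{j'}\ge g_l/n$. Hence $k,l$ determine $j$, and then $i$. So there are at most $n^2$ such parallelograms.

For the others $i\ge2$ and $ng_i\ge a_i-a_1\ge g_l/n$. Thus $g_i\le g_j,g_k\le g_l\le n^2g_i$, and the four vertices lie in sets $A^{(\mu_1)},\dots,A^{(\mu_4)}$ whose labels differ by $O(\log n)$. By (\ref{f:holder4}), given labels account for at most $\sum_{q}\E(A^{(\mu_q)})$ parallelograms. Each $\mu$ occurs in $O(\log^3n)$ such quadruples of labels.
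\end{proof}

\begin{lemma}
\label{l:balanced_sumset}
Let $A,B$ be convex, $|A|=|B|=n\ge6$. Then either $|A+B|,|A-B|\gg n^2$, or each of $A,B$ contains a balanced convex set of size $\gg n/\log n$.
\end{lemma}

\begin{proof}
Put $m=\lfloor n/3\rfloor$ and $\gamma=b_m-b_{m-1}$. Suppose that $ng_m\le\gamma$. The first $m$ elements of $A$ then have diameter less than $\gamma$, while the last $m$ elements of $B$ are $\gamma$--separated. These two sets have $m^2$ distinct sums and $m^2$ distinct differences. If $g_{2m}\ge n\gamma$, the same is true of the last $m$ elements of $A$ and the first $m$ elements of $B$.

In the remaining case $g_{2m}<n^2g_m$. So $a_m,\dots,a_{2m}$ are covered by $O(\log n)$ of the sets $A^{(\mu)}$, and one of these has size $\gg n/\log n$. The argument for $B$ is symmetric.
\end{proof}

\section{Further bounds for energies and sumsets}
\label{sec:applications}

In both proofs below, Proposition \ref{p:triples} controls the short differences with fewer than $\tau$ representations, and Corollary \ref{c:short} controls the rest. The threshold is chosen by means of the inequality
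\begin{equation}\label{f:optimize}
    \min_{\tau>0}\,\big(F\tau^{1/2}+G\tau^{-1/3}\big)\le2F^{2/5}G^{3/5}\,,\qquad F,G>0\,,
\end{equation}
which follows on taking $\tau=(G/F)^{6/5}$.

\begin{proof}[Proof of Theorem \ref{t:energy}]
Since $\sum_\mu|A^{(\mu)}|\le|A|$, Lemma \ref{l:balanced_energy} allows us to assume that $A$ is balanced. Put $n=|A|$, $\ell=1+\log n$ and $R=A*A$. There is $\Delta\ge1$ such that the set $S=\{p:\Delta\le R(p)<2\Delta\}$ satisfies $\E(A)\le4\ell|S|\Delta^2$. Define $K$ by
$$
    |S|\Delta^2=Kn^2\,.
$$
We have to prove that $K\lesssim n^{13/33}$, so we may assume that $n$ is large and $K\ge n^{1/3}$. Theorem \ref{t:tail} gives $K\ll n^{2/5}$ and
\begin{equation}\label{f:first}
    K^4\Delta\ll n^2\,.
\end{equation}

For $y\in A$ let $d(y)=|\{x\in A:x+y\in S\}|$. Then $\sum_yd(y)\ge|S|\Delta$. Choose $\kappa\ge1$ such that the set $Y=\{y\in A:\kappa\le d(y)<2\kappa\}$ satisfies $\sum_{y\in Y}d(y)\ge|S|\Delta/\ell$. As $|Y|\le n$, we have
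\begin{equation}\label{f:kappa}
    \kappa\ge\frac{|S|\Delta}{2\ell n}=\frac{Kn}{2\ell\Delta}\,.
\end{equation}
Put $H=\lceil8\ell^2n/K\rceil$. For large $n$ we have $\sqrt n\le H\le n/2$, and $L\le K/(4\ell^2)$.

Consider the triples $(x,y,p)\in A\times Y\times S$ with $x+y\in S$ and $p-y\in A$. Their number is
$$
    N=\sum_{y\in Y}d(y)^2\ge\frac{\kappa|S|\Delta}\ell\ge\frac{Kn|S|}{2\ell^2}\ge2n|S|L\,.
$$
Divide them into at most $n|S|L$ classes according to $x$, $p$ and the block containing the index of $y$. By Cauchy--Schwarz, the number $W$ of ordered pairs of distinct triples from the same class satisfies
\begin{equation}\label{f:W_lower}
    W\ge\frac{N^2}{n|S|L}-N\ge\frac{N^2}{2n|S|L}\ge\frac{\kappa^2KH}{4\ell^2}\,.
\end{equation}

Such a pair has the form $(x,y,p)$, $(x,z,p)$ with $(y,z)\in\Pc_H\cap Y^2$. Given $y$ and $z$, the number of choices of $x$ is
$$
    m(y,z)=|\{x\in A~:~x+y,\,x+z\in S\}|\le2\kappa\,.
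$$
Each choice of $p$ gives a representation $y-z=(p-z)-(p-y)$ by elements of $A$. Since $A$ is balanced and $(y,z)\in\Pc_H$, the indices in any representation of $y-z$ differ by at most $2H$. Therefore
$$
    W\le\sum_{(y,z)\in\Pc_H\cap Y^2}m(y,z)\,\rho_{2H}(y-z)\,.
$$
Proposition \ref{p:triples}, with $B=A$ and with $2H$ in place of $H$, shows that
$$
    \sum_{(y,z)\in\Pc_H\cap Y^2}m(y,z)\,\rho_{2H}(y-z)^{1/2}\lesssim\frac{n^{5/2}H}\Delta\,.
$$
We use this for the pairs with $\rho_{2H}(y-z)<\tau$. For the other pairs we use $m(y,z)\le2\kappa$ and (\ref{f:short_tail}). Thus, for every $\tau>0$,
$$
    W\lesssim\frac{n^{5/2}H}\Delta\,\tau^{1/2}+\kappa(nH)^{4/3}\tau^{-1/3}\,.
$$
By (\ref{f:optimize}) we get $W^5\lesssim\kappa^3n^9H^6\Delta^{-2}$. Comparison with (\ref{f:W_lower}) gives
$$
    \kappa^7K^5\Delta^2\lesssim n^9H\,.
$$
Substituting (\ref{f:kappa}) and $H\lesssim n/K$, and then using (\ref{f:first}), we arrive at
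$$
    K^{13}\lesssim n^3\Delta^5\ll n^{13}K^{-20}\,.
$$
Hence $K\lesssim n^{13/33}$ and $\E(A)\lesssim n^{79/33}$.
\end{proof}

\begin{corollary}
Let $A\subset\Z$ be convex, $|A|=n$, and let $P(\theta)=\sum_{a\in A}e^{2\pi ia\theta}$. Then for every $\eps>0$,
$$
    \int_0^1|P(\theta)|^4\,d\theta\ll_\eps n^{79/33+\eps}\qquad\mbox{and}\qquad\int_0^1|P(\theta)|\,d\theta\gg_\eps n^{10/33-\eps}\,.
$$
\end{corollary}

\begin{proof}
The first integral equals $\E(A)$. The second bound follows from the first and from $n=\int|P|^2\le(\int|P|)^{2/3}(\int|P|^4)^{1/3}$.
\end{proof}

Theorem \ref{t:energy} already implies $|A+A|\gtrsim n^{53/33}$. One can do better, because a small sumset makes most of the sums popular. We apply Proposition \ref{p:triples} at two different scales.

\begin{proof}[Proof of Theorem \ref{t:sumset}]
By Lemma \ref{l:balanced_sumset} we may pass to balanced convex subsets, and after deleting end points we may take them to be of equal size. So it suffices to prove the following. If $A,B$ are as in Proposition \ref{p:triples} and $|A+B|=n^2/K$, then $K\lesssim n^{4/11}$. This covers differences as well, since negatives of convex sets are allowed. Note that $1\le K\le n$.

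Put $R=A*B$, and call a pair $(x,y)\in A\times B$ {\it bad} if $R(x+y)<K/6$. There are at most $n^2/6$ bad pairs. Let $X\subseteq A$ and $Y\subseteq B$ consist of the elements which belong to at most $n/3$ bad pairs. Then $|X|,|Y|\ge n/2$, and by Cauchy--Schwarz
$$
    \big(\E(X)\E(Y)\big)^{1/2}\ge\E(X,Y)\ge\frac{|X|^2|Y|^2}{|A+B|}\ge\frac{Kn^2}{16}\,.
$$
Interchanging $A$ and $B$ if necessary, we have $\E(Y)\ge Kn^2/16$. Negating both sets if necessary, we may also assume that $B$ is convex. Short pairs will refer to $B$.

For any $y,z\in Y$ there are at least $n/3$ elements $x\in A$ such that neither $(x,y)$ nor $(x,z)$ is bad. Since $\rho_H^Y\le\rho_H$, Proposition \ref{p:triples} gives
\begin{equation}\label{f:three_halves}
    \sum_t\rho_H^Y(t)^{3/2}\lesssim\frac{n^{3/2}H}K\qquad\mbox{for all integers }\sqrt n\le H\le n\,.
\end{equation}
First take $H=n$. We have $\rho_n^Y(t)=(Y\circ Y)(t)$ for $t\ne0$, and $(Y\circ Y)(0)^{3/2}\le n^{5/2}/K$. Hence
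\begin{equation}\label{f:global}
    \E_{3/2}(Y)\lesssim n^{5/2}K^{-1}\,.
\end{equation}

Now take $H=\lceil n^{6/11}\rceil$, so that $L\ll n^{5/11}$. By (\ref{f:three_halves}) and (\ref{f:short_tail}), for every $\tau>0$,
$$
    \sum_t\rho_H^Y(t)^2\lesssim\frac{n^{3/2}H}K\,\tau^{1/2}+(nH)^{4/3}\tau^{-1/3}\,.
$$
So (\ref{f:optimize}) gives
\begin{equation}\label{f:local}
    \sum_t\rho_H^Y(t)^2\lesssim n^{7/5}H^{6/5}K^{-2/5}\,.
\end{equation}
Split the sum $\E(Y)=\sum_x(Y\circ Y)(x)^2$ at the value $4L$, and apply Lemma \ref{l:local} to the larger values. Using (\ref{f:global}) and (\ref{f:local}), we find
$$
    Kn^2\ll\E(Y)\le(4L)^{1/2}\,\E_{3/2}(Y)+4L\sum_t\rho_H^Y(t)^2\lesssim n^{30/11}K^{-1}+n^{138/55}K^{-2/5}\,.
$$
Thus either $K^2\lesssim n^{8/11}$ or $K^{7/5}\lesssim n^{28/55}$. In both cases $K\lesssim n^{4/11}$.
\end{proof}

\end{document}
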